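\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Id}{\operatorname{I}}
\newcommand{\Pc}{\operatorname{Pc}}
\newcommand{\Cent}{\operatorname{C}}
\newcommand{\df}{\operatorname{def}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\tr}{\mathbf{t}}
\numberwithin{equation}{subsection}

\begin{document}

\title{Conjugation in Coxeter groups in linear time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the conjugacy problem in any Coxeter group $W$ of finite rank can be solved in linear time, by an algorithm which also finds a conjugator. We also prove that $W$ has linear conjugator length. This bound holds for simultaneous conjugacy, with a constant independent of the number of elements, and it passes to all finite-index subgroups. Our starting point is the description of affine coconjugation sets by mod-sets, due to Mili\'cevi\'c, Schwer, and Thomas. For general $W$ we replace the coroot lattice by the free abelian group on the walls. A consistent orientation of the walls need not come from an element of $W$. The key step is to show that this failure is confined, up to bounded error, to affine parabolic subgroups.
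\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Moussong~\cite{Moussong} proved that every Coxeter group of finite rank is a CAT(0) group. Conjugate elements therefore have a conjugator of at most exponential length, and the conjugacy problem is decidable (see~\cite[Chapter III.$\Gamma$.1]{BridsonHaefliger}). In 1994, Krammer gave an algorithm which runs in polynomial time (see~\cite{Krammer}). Linear time is known in special cases, notably for affine Coxeter groups~\cite[Section 4.2]{Krammer} and, by work of Epstein and Holt~\cite{EpsteinHolt}, for word hyperbolic ones. These two families also have conjugators of linear length, by results of Santos Rego and Schwer~\cite{SantosRegoSchwer} and Lys\"enok~\cite{Lysenok}, respectively. To our knowledge, it has remained open whether either linear bound holds in all Coxeter groups. In this paper we prove both.

\subsection{Conjugators and coconjugation sets}

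Throughout, $(W,S)$ is a Coxeter system with $S$ finite and length function $\ell$. Running times refer to a random access machine on which operations with integers of $O(\log n)$ bits have unit cost. The system $(W,S)$ is fixed, and is not part of the input. Our first main result is proved in Section~\ref{sec:algorithm}.

\begin{thm}[Linear time]\label{thm:time}
There is an algorithm which, given words over $S$ of total length $n$ representing $x,x' \in W$, decides in time $O(n)$ whether $x$ and $x'$ are conjugate. If they are, it returns within the same time a word for an element $y$ with $yxy^{-1} = x'$.
\end{thm}

For tuples $\x = (x_1,\dots,x_k)$ and $\x' = (x'_1,\dots,x'_k)$ in $W$, we extend the terminology of~\cite{MSTaffine} and define the \emph{coconjugation set}
\[
\Cent(\x,\x') = \{ y \in W \mid y x_i y^{-1} = x_i' \text{ for all } i \}.
\]
This set is either empty or a coset of the centralizer $\Cent(\x) = \Cent(\x,\x)$. Our second main result, proved in Section~\ref{sec:length}, says that the entire coset is described by short elements.

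\begin{thm}[Short conjugators]\label{thm:length}
There is a constant $C = C(W,S)$ with the following property. Let $n \geq 1$, and let $\x$ and $\x'$ be $k$-tuples of elements of length at most $n$, for any $k$. Then:
\begin{enumerate}
\item if $\Cent(\x,\x')$ is nonempty, it contains an element of length at most $Cn$; and
\item $\Cent(\x)$ is generated by elements of length at most $Cn$.
\end{enumerate}
\end{thm}

\begin{corollary}\label{cor:finiteIndex}
Let $G$ be a finite-index subgroup of $W$. If two tuples of elements of length at most $n$ are conjugate by an element of $G$, then they are conjugate by an element of $G$ of length $O(n)$. In particular, the conjugator length function of $G$ is at most linear.
\end{corollary}

\begin{rmk}
Linear conjugator length is optimal for every infinite $W$. Indeed, $W$ then has arbitrarily long reflections $r$, and any element conjugating a simple reflection to $r$ has length at least $(\ell(r)-1)/2$. We make no claim about how our constants depend on $(W,S)$.
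\end{rmk}

\subsection{Mod-sets beyond the affine case}

Mili\'cevi\'c, Schwer, and Thomas~\cite{MSTaffine,MSTeuclid} describe conjugation in an affine Coxeter group by one linear equation. Write $\tr^\lambda$ for translation by an element $\lambda$ of the coroot lattice $R^\vee$, and let $u,w,w'$ lie in the finite Weyl group. Then $\tr^\eta u$ conjugates $\tr^\lambda w$ to $\tr^{\lambda'}w'$ exactly when $uwu^{-1} = w'$ and
\begin{equation}\label{eq:mod}
\lambda' - u\lambda = (\Id - w')\eta.
\end{equation}
Existence of $\eta$ is thus governed by the \emph{mod-set} $(\Id - w')R^\vee$, and uniqueness by the fix-set of $w'$.

There is an equation of the same form in every Coxeter group. Let $M$ be the free abelian group on the oriented walls, where reversing an orientation changes the sign. Let $\nu(w) \in M$ be the sum of the walls crossed on the way from $1$ to $w$. Then $\ell(w)$ is the $\ell^1$-norm of $\nu(w)$, and $yxy^{-1} = x'$ implies
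\[
\nu(x') - y\nu(x) = (\Id - x')\nu(y).
\]
For $z$ in a suitable finite-index subgroup, the class of $\nu(z)$ modulo the mod-set $(\Id - z)M$ records the orbits of walls which $z$ pushes forward. A conjugator must match these orbits up, and once this is done, the only remaining freedom comes from walls fixed by $z$. This is the content of Lemma~\ref{lem:axial}, where we work with sets of roots in place of their sums.

The new difficulty is that most vectors in $M$ are not of the form $\nu(y)$. This is so even for vectors which come from a consistent choice of one side of every wall. We call such a choice a \emph{vertex}.

\begin{example}\label{eg:A2}
In type $\tilde A_2$, the walls are the integer level sets of three linear functions with $f_1 + f_2 + f_3 = 0$. A vertex chooses one strip in each parallel class, so the vertices form a copy of $\Z^3$. In the coordinates $a_i = \lceil f_i \rceil$, the alcoves are the vertices with $a_1 + a_2 + a_3 \in \{1,2\}$. A rotation of order $3$ about the origin permutes the coordinates cyclically. It fixes all the vertices $(k,k,k)$, which are arbitrarily far from the alcoves.
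\end{example}

Proposition~\ref{prop:feet} shows that this example is typical. A greedy walk towards a vertex can get stuck far from it only because of an affine parabolic subgroup, and the walk then stops at a place where that subgroup is standard. There we can use~\eqref{eq:mod}.

\subsection{Discussion of related work}

Our division into finite, affine, and indefinite cases is the one used by Krammer~\cite{Krammer}. The three kinds of roots in Section~\ref{sec:axial} are a version of his periodic, odd, and even roots. Proposition~\ref{prop:essential} is a quantitative form of his theorem that essential elements of indefinite Coxeter groups have virtually cyclic centralizers, and is close to the description of rank one elements by Caprace and Fujiwara~\cite{CapraceFujiwara}. A different approach to conjugacy, through cyclic shifts, is developed by Marquis~\cite{Marquis}.

Our vertices are those of the cube complex of Niblo and Reeves~\cite{NibloReeves}. Haglund and Wise~\cite{HaglundWise} used this complex to embed a finite-index subgroup of $W$ in a right-angled Artin group. In Section~\ref{sec:colors} we obtain the form of their embedding that we need by a congruence argument. Like them, we rely on work of Caprace~\cite{Caprace}.

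Crisp, Godelle, and Wiest~\cite{CGW} solved the conjugacy problem in linear time in right-angled Artin groups and in fundamental groups of compact special cube complexes. We borrow their pyramidal normal form in Section~\ref{sec:essentialAlg}. Their theorem does not cover Coxeter groups, which have torsion and in general do not act cocompactly on the Niblo--Reeves complex. An embedding in a right-angled Artin group is not enough by itself, since Bestvina--Brady groups can have quadratic conjugator length~\cite{GarciaMejiaMigliorini}.

Abbott and Behrstock~\cite{AbbottBehrstock} bound conjugators linearly for Morse elements of hierarchically hyperbolic groups; for hierarchical hyperbolicity of Coxeter groups, see Cashen, Chu, and Tao~\cite{CashenChuTao}. Theorem~\ref{thm:length} places no condition on the elements. We refer to~\cite{BridsonRileySale} for a survey of conjugator length.

\subsection{Structure of the paper}

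Section~\ref{sec:prelim} collects the results we quote and treats the affine case. Section~\ref{sec:vertices} compares vertices with chambers, and Section~\ref{sec:axes} studies the axes of elements of infinite order. We prove Theorem~\ref{thm:length} and Corollary~\ref{cor:finiteIndex} in Section~\ref{sec:length}, and Theorem~\ref{thm:time} in Section~\ref{sec:algorithm}.

\section{Preliminaries}\label{sec:prelim}

We review roots in Section~\ref{sec:roots}, parabolic closures in Section~\ref{sec:parabolic}, and traces in Section~\ref{sec:traces}. In Section~\ref{sec:affine} we deduce the affine case of our theorems from~\eqref{eq:mod}. From now on, $C$ denotes a constant which depends only on $(W,S)$ and may change from line to line.

\subsection{Roots and chambers}\label{sec:roots}

Let $V$ be the standard geometric representation of $W$, with basis $\{\alpha_s \mid s \in S\}$, form $B(\alpha_s,\alpha_t) = -\cos(\pi/m_{st})$, and root system $\Phi = \Phi^+ \sqcup -\Phi^+$. We identify $w \in W$ with the set of roots $w\Phi^+$, and call this set a \emph{chamber}. We write $\alpha \leq \beta$ if every chamber containing $\alpha$ contains $\beta$. This partial order is inclusion of half-spaces. It is preserved by $W$ and reversed by negation, and the simple roots are minimal in $\Phi^+$. Two roots $\alpha,\beta$ \emph{cross} if $\alpha$ is comparable with neither $\beta$ nor $-\beta$. A subset of a poset is \emph{convex} if it contains everything between any two of its elements.

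We use the following standard facts; see~\cite[Chapter 5]{Humphreys} and~\cite[Sections 2 and 3.1]{Caprace}.
\begin{itemize}
\item[(R1)] Roots $\alpha,\beta$ are comparable if and only if $B(\alpha,\beta) \geq 1$, so they cross if and only if $|B(\alpha,\beta)| < 1$. The form $B$ takes finitely many values on crossing pairs.
\item[(R2)] A bounded subset of $V$ contains finitely many roots.
\item[(R3)] If $f \in V^*$ and $wf$ are both nonnegative on all simple roots, then $w$ lies in the subgroup generated by $\{ s \in S \mid f(\alpha_s) = 0\}$.
\end{itemize}

We also need three deeper results. The first is due to Brink and Howlett~\cite[Theorem 2.8]{BrinkHowlett}, and the other two to Caprace~\cite[Sections 1.2 and 1.3]{Caprace}. We count $\tilde A_1$ among the irreducible affine types.

\begin{thm}[Brink--Howlett, Caprace]\label{thm:walls}\
\begin{enumerate}
\item The poset $\Phi^+$ has finitely many minimal elements.
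\item Any two walls of the Davis complex at distance at least $C$ are separated by a third wall. Consequently, $B$ takes finitely many values on the covering pairs of $\Phi$.
\item There is a sequence $r_k \to \infty$ such that for every chain $\beta_0 < \dots < \beta_k$ with $k \geq 1$, either $B(\beta_0,\beta_k) \geq r_k > 1$, or the reflections in all the $\beta_i$ lie in one parabolic subgroup of irreducible affine type.
\end{enumerate}
\end{thm}

\subsection{Parabolic closures}\label{sec:parabolic}

For $J \subseteq S$, let $W_J$ be the standard parabolic subgroup and $\Phi_J$ its root system. Let $J^\perp$ be the set of elements of $S \setminus J$ commuting with $J$. Every $Z \subseteq W$ lies in a smallest parabolic subgroup $\Pc(Z)$, which is finite if $\langle Z \rangle$ is finite. A proper inclusion of parabolic subgroups increases the rank. We call $x$ \emph{essential} if $\Pc(x) = W$. We call $W$ \emph{indefinite} if it is irreducible, infinite, and not affine.

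\begin{thm}[Deodhar~\cite{Deodhar}, see also Section 3.1 of~\cite{Krammer}]\label{thm:Deodhar}
Suppose that all irreducible components of $W_J$ are infinite. If $wW_Jw^{-1} = W_{J'}$, then $J' = J$ and $w \in W_{J \cup J^\perp} = W_J \times W_{J^\perp}$.
\end{thm}

\begin{corollary}\label{cor:normal}
Let $W$ be irreducible, and let $H \leq W$ have $\Pc(H) = W$. Then every parabolic subgroup normalized by $H$ is either finite or equal to $W$.
\end{corollary}

\begin{proof}
The group $H$ normalizes the product of the infinite components of such a subgroup, which we may assume to be $W_J$. By Theorem~\ref{thm:Deodhar} we have $S = J \cup J^\perp$, so $J = \emptyset$ or $J = S$.
\end{proof}

In particular, if $W$ is indefinite then all nonzero powers of an essential element are essential.

\subsection{Traces}\label{sec:traces}

Let $\Sigma$ be a finite set with a fixed-point-free involution $a \mapsto -a$. Suppose that $\Sigma$ carries a symmetric irreflexive relation, called \emph{independence}, which is unchanged when either argument is negated. Letters which are not independent are \emph{dependent}. A \emph{trace} is a word over $\Sigma$, up to swapping adjacent independent letters.

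A \emph{heap} is a finite $\Sigma$-labeled poset in which elements with dependent labels are comparable, and covering pairs have dependent labels. The linear extensions of a heap spell the words of one trace, and this is a bijection between traces and isomorphism classes of heaps. Prefixes of the trace correspond to lower sets of the heap (see~\cite{Traces}). The \emph{first letters} of a trace are the labels of its minimal elements. A trace is \emph{reduced} if no covering pair has labels $a$ and $-a$.

Let $A$ be the right-angled Artin group generated by $\Sigma$, in which $-a = a^{-1}$ and independent letters commute. Each $g \in A$ is represented by a unique reduced trace, whose length we denote by $|g|$. Repeatedly cancelling a first letter against an inverse last letter gives $g = ptp^{-1}$, where $t$ is \emph{cyclically reduced}. The traces $t^j$ and $pt^jp^{-1}$ are then reduced for all $j \neq 0$ (see~\cite{Servatius,CGW}).

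Following~\cite{Wrathall,CGW}, we store a reduced trace as a bounded number of double-ended lists. For each pair of dependent letters $a,b$, allowing $a = b$, we keep the subword on $\{\pm a, \pm b\}$. A letter is first exactly when it heads every list in which it may occur. So we can read off the first and last letters, and multiply by a letter on either side, in constant time. Reduction and cyclic reduction thus take linear time.

\subsection{Affine coconjugation sets}\label{sec:affine}

For single elements, the next result is essentially contained in~\cite{Krammer,MSTaffine,SantosRegoSchwer}.

\begin{prop}\label{prop:affine}
Theorems~\ref{thm:time} and~\ref{thm:length} hold if $W$ is irreducible affine.
\end{prop}

\begin{proof}
Write $x_i = \tr^{\lambda_i}w_i$ and $x_i' = \tr^{\lambda_i'}w_i'$. The vectors $\lambda_i,\lambda_i'$ have norm at most $Cn$. Fix $u$ in the finite Weyl group with $uw_iu^{-1} = w_i'$ for all $i$. By~\eqref{eq:mod}, we have $\tr^\eta u \in \Cent(\x,\x')$ if and only if $(\Id - w_i')\eta = \lambda_i' - u\lambda_i$ for all $i$.

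If this system is solvable, we may keep just one equation for each value of $w_i'$. It then reads $D\eta = \mu$, where $\mu$ has norm at most $Cn$ and the integer matrix $D$ belongs to a finite list. The joint mod-set $DR^\vee$ is free abelian, so we can fix a linear section of $D$ over it, together with a basis of $\ker D \cap R^\vee$. The section gives a solution $\eta_u$ of norm at most $Cn$. When $\x = \x'$, the elements $\tr^{\eta_u}u$ and the translations by the chosen basis generate $\Cent(\x)$. This proves Theorem~\ref{thm:length}.

For Theorem~\ref{thm:time}, we compute $(\lambda,w)$ and $(\lambda',w')$ by reading the input once. For each $u$, a precomputed Smith normal form of $\Id - w'$ decides~\eqref{eq:mod} and gives $\eta_u$. We write $\tr^{\eta_u}u$ using fixed words for a basis of translations.
\end{proof}

\section{Vertices and chambers}\label{sec:vertices}

In Section~\ref{sec:colors} we attach a trace to each pair of vertices. We study the roots of affine parabolic subgroups in Section~\ref{sec:flats}, and use them in Section~\ref{sec:feet} to measure the distance from a vertex to the chambers.

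\subsection{Colors}\label{sec:colors}

Let $\cO$ be the ring generated by the algebraic integers $2B(\alpha_s,\alpha_t)$, and let $L = \bigoplus_{s} \cO\alpha_s$. Then $L$ is $W$-invariant and contains $\Phi$. Let $F_0$ be the set of values of $2B$ on crossing pairs. Let $F_1$ consist of $2$ and the values of $2B$ on covering pairs. These sets are finite, and $\cO$ is a free abelian group of finite rank. We may therefore fix an integer $q \geq 1$ such that $F_0 \cup F_1 \cup -F_1$ injects into $\cO/q\cO$.

\begin{definition}[Colors]
The \emph{color} $[\alpha]$ of a root $\alpha$ is its image in $L/qL$. We write $\Sigma$ for the set of colors. Two colors $a,b$ are \emph{independent} if $2B(a,b) \in \cO/q\cO$ lies in the image of $F_0$. We write $\Gamma$ for the kernel of the action of $W$ on $L/qL$, and $m$ for its index.
\end{definition}

By the choice of $q$, the set $\Sigma$ is as in Section~\ref{sec:traces}, and $W/\Gamma$ acts on the corresponding group $A$. Crossing roots have independent colors, while the colors of a covering pair are dependent and not opposite. Roots of the same color neither cross nor are opposite.

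Distinct roots of a finite parabolic subgroup do cross or are opposite, so they have distinct colors. Hence $\Gamma$ is torsion-free, and finite subgroups of $W$ have order at most $m$.

\begin{definition}[Vertices]
A \emph{vertex} is an upper set $v \subset \Phi$ which contains exactly one root from each pair $\pm\alpha$, and has $v \setminus \Phi^+$ finite. For vertices $u,v$, put $N(u,v) = u \setminus v$ and $d(u,v) = |N(u,v)|$. To \emph{reverse} a subset $I \subseteq u$ is to replace $u$ by $(u \setminus I) \cup -I$.
\end{definition}

Every chamber is a vertex, and $d$ is a $W$-invariant metric with $d(1,w) = \ell(w)$.

\begin{lemma}\label{lem:vertices}
Let $u,v,v'$ be vertices.
\begin{enumerate}
\item The set $N(u,v)$ is convex in $\Phi$, and any two of its roots cross or are comparable. Labeled by colors, it is the heap of a reduced trace $\tau(u,v)$.
\item Reversing a lower set of $N(u,v)$ in $u$ gives a vertex.
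\item In $A$ we have $\tau(u,v)\tau(v,v') = \tau(u,v')$, and $\tau(wu,wv) = w\tau(u,v)$ for all $w \in W$.
\item Given a strictly increasing sequence of roots indexed by $\Z$, the vertex $v$ contains some of its terms but not all.
\end{enumerate}
\end{lemma}

\begin{proof}
Convexity holds because $u$ and $v$ are upper sets. For $\alpha,\beta \in N(u,v)$, the relation $\alpha \leq -\beta$ is excluded by $u$, and $-\alpha \leq \beta$ by $v$. The rest of (1) follows from the properties of colors.

Suppose that the set obtained in (2) by reversing $I$ is not an upper set. Then it contains roots $\alpha,\beta$ with $\alpha < -\beta$. These cannot both lie in $u$ or both lie in $v$. By symmetry we may assume $\alpha \in N(u,v) \setminus I$ and $-\beta \in I$, which contradicts $I$ being a lower set.

For (3), put $K_u = N(u,v) \cap N(u,v')$, define $K_v$ and $K_{v'}$ similarly, and let $p_u,p_v,p_{v'}$ be their traces. Then $N(u,v) = K_u \sqcup -K_v$ with $K_u$ a lower set, so $\tau(u,v) = p_up_v^{-1}$. The same holds for the other two pairs, and the first identity follows. The second is clear.

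For (4), a chamber which omits one term omits all earlier terms, and a chamber which contains one term contains all later terms. Now $v$ differs from each of these chambers in finitely many roots.
\end{proof}

Since $|\tau(u,v)| = d(u,v)$, the vertex $v$ is determined by $u$ and $\tau(u,v)$. In particular, $z \mapsto \tau(1,z)$ is an injective homomorphism $\Gamma \to A$. Note also that the roots of any one color in $N(u,v)$ form a chain.

\subsection{Flats and pencils}\label{sec:flats}

Let $W_J$ be irreducible affine. The radical of $B$ on the span of $\Phi_J$ is spanned by a vector $\delta_J$ with positive coefficients. We have $B(\alpha_s,\delta_J) \leq 0$ for all $s \in S$, with equality exactly when $s \in J \cup J^\perp$.

A \emph{flat} is a set of roots $\Psi = w\Phi_J$ with $W_J$ irreducible affine, and we put $\delta_\Psi = w\delta_J$. The flats $\Phi_J$ are called \emph{standard}. A \emph{pencil} of $\Psi$ is a class of roots of $\Psi$ modulo $\R\delta_\Psi$, that is, an oriented parallel class of walls in the Euclidean tessellation. A flat has at most $C$ pencils. Each pencil is a chain, whose terms in order form a bi-infinite arithmetic progression. Its common difference lies in $L$, so the colors along a pencil have period $q$. Comparable roots of $\Psi$ lie in the same pencil.

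\begin{lemma}\label{lem:pencil}
Let $\xi$ be a pencil of a flat $\Psi$, and let $\delta = \delta_\Psi$.
\begin{enumerate}
\item Any two roots of $\xi$ determine both $\xi$ and $\Psi$.
\item If $\beta < \alpha$ and $\alpha \in \xi$, then $\beta \in \xi$ or $B(\beta,\delta) > 0$. In particular, $\xi$ is convex in $\Phi$.
\item If $N(u,v)$ contains more than $|F_0|$ roots of $\xi$, then $B(\beta,\delta) \leq 0$ for all $\beta \in u \cap v$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume $\Psi = \Phi_J$. The roots orthogonal to $\delta$ are those of $\Phi_J \cup \Phi_{J^\perp}$. Two roots of $\xi$ determine the line $\R\delta$, and $\Psi$ is the irreducible component of $\Phi \cap \delta^\perp$ containing them. This proves (1).

For (2), a root orthogonal to $\delta$ is comparable with $\alpha$ only if it lies in $\xi$. If $B(\beta,\delta) < 0$, then $\beta \in \Phi^+ \setminus \Phi_J$, so $\beta$ belongs to every chamber of $W_J$. Some such chamber omits $\alpha$, so $\beta \not< \alpha$. Convexity follows by applying this to both $\xi$ and $-\xi$.

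For (3), suppose $\beta \in u \cap v$ has $B(\beta,\delta) > 0$, and let $\alpha \in \xi \cap N(u,v)$. The relations $\beta < \pm\alpha$ are excluded by $v$ and $u$, and the relations $-\beta < \pm\alpha$ by (2). So $2B(\beta,\alpha) \in F_0$. But $B(\beta,\cdot)$ is injective on $\xi$, so there are at most $|F_0|$ such roots $\alpha$.
\end{proof}

\subsection{Feet}\label{sec:feet}

We now approximate vertices by chambers.

\begin{definition}[Feet and defects]
A chamber $c$ is a \emph{foot} of a vertex $v$ if $c\alpha_s \in v$ for all $s \in S$. The \emph{defect} of $v$ in a flat $\Psi$ is
\[
\df_\Psi(v) = \min_{w \in W} |N(v,w) \cap \Psi|.
\]
\end{definition}

Feet are found by the following procedure, which we call the \emph{walk}. Its input is a chamber $c$ and an element $g \in A$. As long as $[c\alpha_s]$ is a first letter of $g$ for some $s \in S$, it outputs $s$ and replaces $(c,g)$ by $(cs,[c\alpha_s]^{-1}g)$. Only the image of $c$ in $W/\Gamma$ is needed, so the walk takes time $O(|g|+1)$.

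\begin{lemma}\label{lem:walk}
If $g = \tau(c,v)$ for a vertex $v$, then the walk ends at $(c',\tau(c',v))$ for a foot $c'$ of $v$. For any $g \in A$ and any chamber $c'$, the walk ends at $(c',1)$ if and only if $g = \tau(c,c')$. In that case it outputs a reduced word for $c^{-1}c'$.
\end{lemma}

\begin{proof}
Since $\tau(c,cs) = [c\alpha_s]$, the walk preserves the product $\tau(1,c)g$. If $g = \tau(c,v)$, then $[c\alpha_s]$ is a first letter of $g$ exactly when $d(cs,v) < d(c,v)$, that is, when $c\alpha_s \notin v$. It remains to note that the only foot of a chamber is the chamber itself.
\end{proof}

From any word for $w \in W$ we can compute $\tau(1,w)$ in linear time, using Lemma~\ref{lem:vertices}(3). So we can also find a reduced word for $w$ in linear time.

\begin{prop}\label{prop:feet}
There is a constant $C_0$ such that the following hold for every foot $c$ of every vertex $v$.
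\begin{enumerate}
\item If $\df_\Psi(v) > C_0$, then the flat $c^{-1}\Psi$ is standard.
\item If $k \geq 0$ and $\df_\Psi(v) \leq k$ for all flats $\Psi$, then $d(c,v) \leq C_0(k+1)$.
\end{enumerate}
\end{prop}

\begin{proof}
We may assume $c = 1$. Then $D = N(1,v)$ is a lower set of $\Phi^+$ which contains no simple root.

Suppose that $D$ contains more than $|F_0|$ roots of a pencil of $\Psi = w\Phi_J$. By Lemma~\ref{lem:pencil}(3), the functional $-B(\cdot,w\delta_J)$ is nonnegative on all simple roots. So is $-B(\cdot,\delta_J)$. By (R3) we get $w \in W_{J \cup J^\perp}$, so $\Psi = \Phi_J$. Since $|D \cap \Psi| \geq \df_\Psi(v)$, this proves (1).

For (2), suppose $D \neq \emptyset$ and let $\beta_0 < \dots < \beta_l$ be a longest chain in $D$. Then $|D| \leq (l+1)|\Sigma|$, and $\beta_0$ is minimal in $\Phi^+$. The root $\beta_l$ is not comparable with any simple root, so $B(\alpha_s,\beta_l) < 1$ for all $s$. Hence $B(\beta_0,\beta_l)$ is at most the sum of the coefficients of $\beta_0$, which is bounded by Theorem~\ref{thm:walls}(1). By Theorem~\ref{thm:walls}(3), either $l \leq C$ and we are done, or the chain consists of more than $|F_0|$ roots of one pencil. In the second case, its flat is a standard flat $\Phi_J$, by the previous paragraph.

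Choose a chamber $w$ with $|N(v,w) \cap \Phi_J| \leq k$, and let $w_J \in W_J$ be the element with $N(1,w_J) = N(1,w) \cap \Phi_J$. For $s \in J$, every root above $\alpha_s$ lies in $v$. So $w$ omits at most $k$ of the roots $\alpha \geq \alpha_s$ in the pencil of $\alpha_s$. The alcove $w_J$ therefore lies in the Euclidean simplex obtained from the fundamental alcove by moving each wall $k$ steps outwards in its pencil. This simplex has diameter at most $C(k+1)$. Thus
\[
l + 1 \leq |D \cap \Phi_J| \leq \ell(w_J) + k \leq C(k+1). \qedhere
\]
\end{proof}

\section{Axes}\label{sec:axes}

In Section~\ref{sec:axial} we describe how an element of $\Gamma$ moves roots. We apply this to parabolic closures in Section~\ref{sec:standard}, and to essential elements in Section~\ref{sec:essential}.

\subsection{Axial vertices}\label{sec:axial}

Let $z \in \Gamma$. A root $\alpha$ is \emph{fixed} if $z\alpha = \alpha$, \emph{forward} if $\alpha < z\alpha$, and \emph{inward} if $-\alpha < z\alpha$. Since $\alpha$ and $z\alpha$ have the same color, one of $\pm\alpha$ is always of one of these three kinds. We write $E(z)$ for the set of forward roots.

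Every fixed root $\beta$ crosses every forward root $\alpha$. Otherwise $\beta$ or $-\beta$ would lie below all the $z^j\alpha$ or above all of them, and some chamber would violate Lemma~\ref{lem:vertices}(4).

A vertex $v$ is \emph{axial} for $z$ if $\tau(v,zv)$ is cyclically reduced.

\begin{lemma}\label{lem:axial}
Let $z \in \Gamma$.
\begin{enumerate}
\item Every chamber $c$ is within distance $d(c,zc)/2$ of an axial vertex.
\item An axial vertex $v$ contains all inward roots, and $E(z) = \bigsqcup_{j \in \Z} N(z^jv,z^{j+1}v)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\tau(c,zc) = ptp^{-1}$ as in Section~\ref{sec:traces}. By Lemma~\ref{lem:vertices}(2), there is a vertex $v$ with $\tau(c,v) = p$. As $z$ acts trivially on $A$, we get $\tau(v,zv) = t$. This proves (1).

If $v$ is axial, then $d(v,z^jv) = j\,d(v,zv)$ for all $j \geq 1$. So along the sequence $(z^jv)_{j \in \Z}$, membership of any given root changes at most once. It never changes for a fixed root. An inward root cannot be absent from two consecutive terms, so it belongs to all of them. By Lemma~\ref{lem:vertices}(4), a forward root belongs to $z^jv$ for $j \ll 0$ but not for $j \gg 0$. This proves (2).
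\end{proof}

\subsection{Making parabolic closures standard}\label{sec:standard}

\begin{prop}\label{prop:standard}
Let $Z \subset \Gamma$ be a set of elements of length at most $n$.
\begin{enumerate}
\item We have $\Pc(Z) = cW_Jc^{-1}$, where $\ell(c) \leq |S|n$ and all components of $W_J$ are infinite.
\item If $z \in \Gamma$ satisfies $\ell(szs) \geq \ell(z)$ for all $s \in S$, then $\Pc(z)$ is standard.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\Pc(Z) = cW_Jc^{-1}$, with $c$ shortest in the coset $cW_{J \cup J^\perp}$. The roots of a finite component of $\Pc(Z)$ would have distinct colors, so $Z$ would project trivially to that component. By minimality of $\Pc(Z)$, there is no such component. Passing to a subset with the same parabolic closure, we may assume $|Z| \leq |S|$.

Let $\alpha \in N(1,c)$. Then $c^{-1}\alpha$ is a negative root outside $\Phi_{J \cup J^\perp}$. So no chamber of $cW_{J \cup J^\perp}$ contains $\alpha$, and by Theorem~\ref{thm:Deodhar} the reflection in $\alpha$ does not normalize $\Pc(Z)$. Hence some $z \in Z$ does not fix $\alpha$. As $z$ preserves $cW_{J \cup J^\perp}$, the chamber $c$ contains none of the roots $z^j\alpha$. Thus $\alpha$ is not inward, and neither of $\pm\alpha$ is forward. It follows that $-\alpha$ is inward, which gives $z^{\pm 1}\alpha < -\alpha$.

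So $z\alpha$ and $z^{-1}\alpha$ are negative roots different from $-\alpha$. In particular $\alpha \in N(1,z)$, and (1) follows. If $Z = \{z\}$ and $c \neq 1$, we may take $\alpha$ to be a simple root $\alpha_s$. Then $\ell(szs) = \ell(z) - 2$, which proves (2).
\end{proof}

\subsection{Essential elements}\label{sec:essential}

In this section $W$ is indefinite. The next lemma rests on the fact that the difference of two comparable roots lies in the imaginary cone~\cite{Dyer,Fu}. We include the short proof.

\begin{lemma}\label{lem:difference}
If $\alpha < \alpha'$, then the stabilizer of $\alpha' - \alpha$ lies in a proper parabolic subgroup.
\end{lemma}

\begin{proof}
After applying an element of $W$, both $\alpha'$ and $-\alpha$ are positive. Subject to this, (R2) lets us minimize the sum of the coefficients of $\lambda = \alpha' - \alpha$. By (R1), we have $B(\alpha',\lambda) = B(-\alpha,\lambda) \leq 0$. If $B(\alpha_s,\lambda) > 0$, then $\alpha_s$ is therefore neither $\alpha'$ nor $-\alpha$, and applying $s$ contradicts minimality. So $B(\alpha_s,\lambda) \leq 0$ for all $s$.

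By (R3), the stabilizer of $\lambda$ lies in $W_T$, where $T = \{ s \mid B(\alpha_s,\lambda) = 0\}$. Suppose $T = S$. Then $B(\alpha,\alpha') = 1$, so $\alpha$ and $\alpha'$ lie in one pencil by Theorem~\ref{thm:walls}(3). Thus $\lambda$ is a multiple of some $w\delta_J$, and $\delta_J$ lies in the radical of $B$. Hence $S = J \cup J^\perp$, which is impossible for $W$ indefinite.
\end{proof}

\begin{prop}\label{prop:essential}
Let $z \in \Gamma$ be essential.
\begin{enumerate}
\item The element $z$ fixes at most $2m$ roots.
\item Suppose that a linear extension of $E(z)$ spells a periodic word $\cdots rrr \cdots$. Then each root in the $i$th copy of $r$ lies below each root in the $j$th copy, whenever $j \geq i + |\Sigma|$.
\item For every chamber $c$, there is $j \in \Z$ with $d(z^j,c) \leq C(\ell(z) + \ell(c^{-1}zc))$.
\item The centralizer of $z$ in $\Gamma$ is infinite cyclic.
\end{enumerate}
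\end{prop}

\begin{proof}
Since $z \neq 1$, there is a forward root $\alpha$, by Lemma~\ref{lem:axial}. Let $\Xi$ be the set of roots $\beta$ for which $B(z^j\alpha,\beta)$ does not depend on $j$. This set is $z$-invariant, and its reflections fix $z\alpha - \alpha$. By Lemma~\ref{lem:difference} and Corollary~\ref{cor:normal}, the parabolic closure of these reflections is finite. So $|\Xi| \leq 2m$. All fixed roots lie in $\Xi$, which gives (1).

A root $\beta$ which crosses every $z^j\alpha$ also lies in $\Xi$, since the numbers $2B(z^j\alpha,\beta) \in F_0$ are congruent modulo $q$. Now consider the graph on the colors of $E(z)$ in which dependent colors are joined. Comparable roots of $E(z)$ are linked by a sequence of covers, so their colors lie in one component. If the graph were disconnected, infinitely many roots of $E(z)$ would therefore cross every $z^j\alpha$. So it is connected. Following a path in this graph, and moving one copy of $r$ to the right at each step, proves (2).

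For (3), let $v$ and $v'$ be axial vertices given by Lemma~\ref{lem:axial}(1) for the chambers $1$ and $c$. Put $E_i = N(z^iv,z^{i+1}v)$, so that $|E_i| \leq \ell(z)$. Let $j$ be least such that $v'$ meets $E_j$; it exists because $d(v,v')$ is finite. By (2), the vertex $v'$ contains $E_i$ for all $i \geq j + |\Sigma|$. So $v'$ and $z^jv$ disagree on at most $|\Sigma|\ell(z)$ forward roots. They agree on all inward roots. Thus $d(z^jv,v') \leq |\Sigma|\ell(z) + m$, and (3) follows.

By (3), the subgroup $\langle z \rangle$ has finite index in the centralizer of $z$. As $\Gamma$ is torsion-free, we obtain (4).
\end{proof}

\section{Short conjugators}\label{sec:length}

In this section we prove Theorem~\ref{thm:length} and Corollary~\ref{cor:finiteIndex}. We keep the notation of that theorem, and write $H$ for the subgroup generated by the entries of $\x$. The group $H_0 = H \cap \Gamma$ is generated by a set $Z = Z^{-1}$ of words of length at most $2m$ in the $x_i^{\pm 1}$. We treat two special cases in Sections~\ref{sec:finite} and~\ref{sec:full}, then combine them with the affine case in Section~\ref{sec:proofLength}.

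\subsection{Finite subgroups}\label{sec:finite}

\begin{lemma}\label{lem:finite}
Theorem~\ref{thm:length} holds when $H$ is finite.
\end{lemma}

\begin{proof}
Every $h \in H$ has length at most $mn$. Choose $\rho \in V^*$ positive on the simple roots, and let $f = \sum_{h \in H} h\rho$. A positive root with $f(\alpha) \leq 0$ lies in some $N(1,h)$, so there are at most $m^2n$ such roots. If $f(\alpha_s) < 0$, then $sf$ is negative on one fewer positive root than $f$ is. Hence $c^{-1}f$ is nonnegative on the simple roots for some $c$ with $\ell(c) \leq m^2n$. Since $f$ vanishes on finitely many roots, (R3) shows that $c^{-1}Hc$ lies in a finite standard parabolic subgroup. The same applies to $\x'$ if it is conjugate to $\x$.

There are finitely many subgroups of finite standard parabolic subgroups, and finitely many isomorphisms between them. Fix a conjugator for each isomorphism which has one, and a finite generating set for the centralizer of each such subgroup. These centralizers are finitely generated because $W$ is a CAT(0) group (see~\cite[Chapter III.$\Gamma$.4]{BridsonHaefliger}). Both claims follow.
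\end{proof}

\subsection{Subgroups with full parabolic closure}\label{sec:full}

\begin{lemma}\label{lem:full}
Theorem~\ref{thm:length} holds when $W$ is indefinite and $\Pc(H) = W$.
\end{lemma}

\begin{proof}
It suffices to find $z_0 \in \Cent(\x)$, possibly trivial and of length at most $Cn$, with the following property. Every $c$ satisfying $\ell(c^{-1}x_ic) \leq n$ for all $i$ has the form $z_0^jc_0$ with $\ell(c_0) \leq Cn$.

Fix such a $c$, and put $n' = 2mn$. Then $d(1,z) \leq n'$ and $d(c,zc) \leq n'$ for all $z \in Z$. The group $H_0$ is infinite and normal in $H$, so $\Pc(H_0) = W$ by Corollary~\ref{cor:normal}.

Suppose first that $H_0$ is abelian, and choose $1 \neq z \in Z$. Then $z$ is essential by Corollary~\ref{cor:normal}. By Proposition~\ref{prop:essential}, we have $c = z^jc_0$ with $\ell(c_0) \leq Cn$, and $H_0$ is infinite cyclic. If $z \in \Cent(\x)$, we take $z_0 = z$. Otherwise some $x_i$ inverts $z$, and $c^{-1}x_ic = c_0^{-1}z^{-2j}x_ic_0$. Hence $\ell(z^{2j}) \leq Cn$. Cyclic reduction of $\tau(1,z)$ shows that $\ell(z^j) \leq \ell(z^{2j})$. So $\ell(c) \leq Cn$, and we take $z_0 = 1$.

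Now suppose that $H_0$ is not abelian. We show that again $\ell(c) \leq Cn$. Let $Y_k$ be the set of conjugates of commutators of elements of $Z$ by words of length at most $k$ over $Z$. Comparing ranks, we have $\Pc(Y_k) = \Pc(Y_{k+1})$ for some $k \leq |S|$. This subgroup is infinite and normalized by $H_0$, so it equals $W$. The elements of $Y_k$ are words of length at most $\kappa = 2|S| + 4$ over $Z$.

Let $\alpha_1 < \dots < \alpha_l$ be the roots of a most frequent color in $N(1,c)$, so that $\ell(c) \leq l|\Sigma|$. Assume for a contradiction that $l \geq 4\kappa n' + 2$. For $z \in Z$, the set $N(1,c) \cap N(z,zc)$ is convex, and omits at most $2n'$ roots from each of $N(1,c)$ and $N(z,zc)$. So the chains $(\alpha_i)$ and $(z\alpha_i)$ meet in an interval of each, which omits at most $2n'$ terms. There is thus an integer $e(z)$ with $|e(z)| \leq 2n'$ and
\[
z\alpha_i = \alpha_{i + e(z)} \quad \text{for } 2n' < i \leq l - 2n'.
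\]
If $2\kappa n' < i \leq l - 2\kappa n'$, then a word of length at most $\kappa$ over $Z$ shifts $\alpha_i$ by the sum of the shifts of its letters. In particular $e(z^{-1}) = -e(z)$, and every element of $Y_k$ fixes $\alpha_i$. There are at least two such indices $i$. By Lemma~\ref{lem:difference}, this contradicts $\Pc(Y_k) = W$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:length} and Corollary~\ref{cor:finiteIndex}}\label{sec:proofLength}

\begin{proof}[Proof of Theorem~\ref{thm:length}]
We may assume that $\x'$ is conjugate to $\x$. Let $H_0'$ be the corresponding subgroup for $\x'$. We are free to conjugate either tuple by an element of length at most $Cn$. By Proposition~\ref{prop:standard}(1), we may therefore assume that $\Pc(H_0)$ and $\Pc(H_0')$ are standard, with all components infinite. By Theorem~\ref{thm:Deodhar}, they are the same subgroup $W_J$. The entries of both tuples normalize $W_J$, as do the elements of $\Cent(\x,\x')$ and $\Cent(\x)$. So all of these lie in
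\begin{equation}\label{eq:product}
W_{J_1} \times \dots \times W_{J_p} \times W_{J^\perp},
\end{equation}
where $J_1,\dots,J_p$ are the components of $J$.

Length is additive over this product, and coconjugation sets split accordingly. It thus suffices to treat each factor, and only finitely many Coxeter systems occur as factors. The projection of $H$ to $W_{J^\perp}$ is finite, so Lemma~\ref{lem:finite} applies. Its projection to $W_{J_i}$ has parabolic closure $W_{J_i}$, so either Proposition~\ref{prop:affine} or Lemma~\ref{lem:full} applies.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:finiteIndex}]
Take $y \in \Cent(\x,\x')$ and generators of $\Cent(\x)$ as in Theorem~\ref{thm:length}. By hypothesis, the cosets $Gy$ and $G$ lie in one orbit of $\Cent(\x)$ acting on the right. So $yh \in G$ for a product $h$ of fewer than $[W:G]$ generators and their inverses.
\end{proof}

\section{The linear-time algorithm}\label{sec:algorithm}

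In this section we prove Theorem~\ref{thm:time}. We consider elements of finite order in Section~\ref{sec:torsionAlg} and essential elements in Section~\ref{sec:essentialAlg}, and complete the proof in Section~\ref{sec:proofTime}. In both cases we first work with vertices, and then return to chambers using Proposition~\ref{prop:feet}.

\subsection{Elements of finite order}\label{sec:torsionAlg}

Let $x$ have finite order and be given by a word of length $n$. Since $\Gamma$ is torsion-free, we have $x^m = 1$.

\begin{lemma}\label{lem:almostFixed}
In time $O(n)$ we can compute $\tau(1,v)$ for a vertex $v$ with $d(v,xv) \leq |\Sigma|$.
\end{lemma}

\begin{proof}
Starting at $v = 1$, we store $\tau(v,xv)$ and the traces $\tau(v,x^j)$ for $0 \leq j < m$. A \emph{step} reverses a minimal root of some $N(v,x^j)$. This gives a vertex, by Lemma~\ref{lem:vertices}(2). The possible steps are read off from the first letters of the $\tau(v,x^j)$. A step of color $a$ replaces each $\tau(v,x^j)$ by $a^{-1}\tau(v,x^j)$, and replaces $\tau(v,xv)$ by $a^{-1}\tau(v,xv)(xa)$. So in constant time we can try all sequences of at most $m$ steps. It suffices to prove that one of them decreases $d(v,xv)$, whenever $d(v,xv) > |\Sigma|$.

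Let $\Delta_0 = \bigcup_{i,j} N(x^i,x^j)$ and $\Delta = \bigcup_{i,j} N(x^iv,x^jv)$. These finite sets are invariant under $x$ and under negation. Steps only reverse roots of $\Delta_0$, so $\Delta \subseteq \Delta_0$. For $\alpha \in \Delta$, put
\[
b(\alpha) = |\{ \beta \in \Delta \mid \beta < \alpha \}| - |\{ \beta \in \Delta \mid \beta > \alpha \}|.
\]
This function is $x$-invariant, odd, and strictly increasing. Since $d(v,xv) > |\Sigma|$, the set $N(v,xv)$ contains two comparable roots, and hence a root $\beta$ with $b(\beta) \neq 0$. Both $\beta$ and $-x^{-1}\beta$ lie in $v$. So the minimum of $b$ on $v \cap \Delta$ is negative. Let $\alpha$ attain it, let $O$ be the $\langle x \rangle$-orbit of $\alpha$, and put $I = O \cap v$.

The set $v \cap \Delta = \bigcup_j N(v,x^jv)$ is a lower set of $v$, so each root of $I$ is minimal in $v$. Distinct roots $\alpha',\alpha'' \in I$ cross. Indeed, they are incomparable, the relation $\alpha' \leq -\alpha''$ is excluded by $v$, and $-\alpha'' \leq \alpha'$ is excluded by the sign of $b$. Thus each root of $I$ stays minimal when others are reversed. As $I \subseteq \Delta_0$, each root of $I$ is omitted by some chamber $x^j$. We can therefore reverse $I$ in at most $m$ steps.

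The resulting vertex $v'$ contains $-O$, and so does $xv'$. Hence $N(v',xv') = N(v,xv) \setminus (O \cup -O)$. Since $\alpha \in \Delta$, the set $N(v,xv)$ meets $O \cup -O$, and so $d(v',xv') < d(v,xv)$.
\end{proof}

\begin{prop}\label{prop:torsion}
Theorem~\ref{thm:time} holds for inputs of finite order.
\end{prop}

\begin{proof}
We show by induction on $|S|$ that in linear time we can find $y$ with $\ell(y^{-1}xy) \leq C$. Conjugacy between elements of bounded length is then settled by a finite table.

Let $v$ be as in Lemma~\ref{lem:almostFixed}, and find a foot $c$ of $v$ by the walk. If all defects of $v$ are at most $C_0 + |\Sigma|$, then Proposition~\ref{prop:feet}(2) gives $\ell(c^{-1}xc) \leq 2d(c,v) + |\Sigma| \leq C$, and we are done.

Otherwise $\df_\Psi(v) > C_0 + |\Sigma|$ for some flat $\Psi$. Then
\[
\df_{x\Psi}(v) \geq \df_{x\Psi}(xv) - |\Sigma| > C_0.
\]
By Proposition~\ref{prop:feet}(1), both $c^{-1}\Psi = \Phi_J$ and $c^{-1}x\Psi$ are standard. By Theorem~\ref{thm:Deodhar}, we get $c^{-1}xc \in W_J \times W_{J^\perp}$.

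So the algorithm computes a reduced word for $c^{-1}xc$. If this is longer than the bound in the first case, its letters lie in $J \cup J^\perp$ for some irreducible affine $J$, which we find by inspection. We handle the factor in $W_{J^\perp}$ by induction. The factor in $W_J$ is conjugate to one of finitely many fixed elements, and Proposition~\ref{prop:affine} finds a conjugator.
\end{proof}

\subsection{Essential elements}\label{sec:essentialAlg}

In this section $W$ is indefinite. We first attach a periodic word to each essential $z \in \Gamma$, adapting~\cite{CGW}.

Let $v$ be the axial vertex obtained by cyclically reducing $\tau(1,z)$, and put $t = \tau(v,zv)$ and $E = E(z)$. Fix a total order on $\Sigma$, and let $a$ be the least color occurring in $E$. The roots of color $a$ in $E$ form a chain $(\alpha_i)_{i \in \Z}$. Put
\[
I_i = \{ \beta \in E \mid \beta \leq \alpha_i \}.
\]
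By Proposition~\ref{prop:essential}(2), each $I_i$ differs from $E \setminus v$ in finitely many roots, and the finite sets $I_i \setminus I_{i-1}$ partition $E$. The set $I_i \setminus I_{i-1}$ is convex, and $\alpha_i$ is both its greatest element and its only root of color $a$. We take the lexicographically least word of its trace, and concatenate these words over $i \in \Z$. The resulting word $\omega(z)$ spells a linear extension of $E$. Up to a shift, it depends only on the colored poset $E$, and $z$ shifts it by $|t|$ letters.

Write $\omega(z) = \cdots rrr \cdots$, where the word $r$ ends in $a$ and is not a proper power. Then $|t| = k|r|$ for an integer $k$. The end of the $j$th copy of $r$ cuts off one of the sets $I_i$. Let $u_j$ be the vertex which has $E \setminus u_j = I_i$ and agrees with $v$ outside $E \cup -E$. It exists by Lemma~\ref{lem:vertices}(2), applied to $N(z^{-l}v,z^lv)$ for large $l$. We have
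\[
\tau(u_j,u_{j+1}) = r \quad \text{and} \quad zu_j = u_{j+k}.
\]

We can compute $r$, $k$, and $\tau(1,u_0)$ in time $O(\ell(z))$, for a suitable choice of origin. Indeed, by Proposition~\ref{prop:essential}(2), one period of $\omega(z)$ lies within a bounded number of copies of $t$. A scan of these copies from right to left finds for each root the least $i$ with $\beta \in I_i$, by consulting the next occurrence of each dependent letter. Least words are found by repeatedly removing the least first letter, and $r$ is found by string matching~\cite{KMP}.

A conjugator may match the axes of two elements in any of $k$ ways, and $k$ can be comparable to $\ell(z)$. The next lemma will let us test each way in time $O(|r|)$.

\begin{lemma}\label{lem:period}
Every foot $c$ of $u_j$ satisfies $d(c,u_j) \leq C|r|$.
\end{lemma}

\begin{proof}
Fix a multiple $l$ of $q$ with $l > |F_0|$. We claim that a pencil $\xi$ contains at most $(l + 2|\Sigma|)|r|$ roots of $E$. Suppose not, and let $\Psi$ be the flat of $\xi$. Since $\xi$ is convex, Proposition~\ref{prop:essential}(2) gives $N(u_i,u_{i+l}) \subset \xi$ for some $i$. By Lemma~\ref{lem:pencil}(3), every $\beta \in u_i$ then has $B(\beta,\delta_\Psi) \leq 0$.

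The set $N(u_i,u_{i+l})$ consists of the lowest $l|r|$ roots of the half-infinite chain $u_i \cap \xi$. For $h \geq 1$, let $u$ be obtained from $u_i$ by reversing the lowest $hl|r|$ roots of this chain. By Lemma~\ref{lem:pencil}(2), no root of $u$ lies below one of the reversed roots, so $u$ is a vertex. The colors along $\xi$ have period $q$, so $\tau(u_i,u) = r^{hl}$. Therefore $u = u_{i+hl}$. As $h$ is arbitrary, $\xi$ contains the infinite set $E \cap u_i$, which $z$ maps into itself. By Lemma~\ref{lem:pencil}(1), we get $z\Psi = \Psi$. This contradicts Corollary~\ref{cor:normal}, and proves the claim.

Now let $\Psi$ be any flat. Nonzero powers of $z$ are essential, so the flats $z^{-h}\Psi$ are pairwise distinct. By Lemma~\ref{lem:pencil}(1), only finitely many flats have a pencil containing two roots of the finite set $N(u_j,1)$. So for some $h \geq 1$, the set $z^hN(u_j,1)$ meets each pencil of $\Psi$ at most once. Since
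\[
N(u_j,z^h) \subseteq N(u_j,z^hu_j) \cup N(z^hu_j,z^h) \subseteq E \cup z^hN(u_j,1),
\]
the claim gives $\df_\Psi(u_j) \leq C|r|$. The result follows from Proposition~\ref{prop:feet}(2).
\end{proof}

\begin{lemma}\label{lem:Gamma}
Given essential $z,z' \in \Gamma$ of length at most $n$, in time $O(n)$ we can find $\gamma \in \Gamma$ with $\gamma z\gamma^{-1} = z'$, or decide that there is none.
\end{lemma}

\begin{proof}
Such a $\gamma$ maps $E(z)$ to $E(z')$, preserving order and colors. So $\omega(z')$ must be a shift of $\cdots rrr \cdots$, and $z'$ must shift it by $k|r|$ letters. We check this by string matching, and answer no if it fails. Otherwise let $u'$ be the vertex for $z'$ at the end of a copy of $r$. We compute $\tau(1,u')$ in time $O(n)$. For every $j$, we have
\begin{equation}\label{eq:powers}
\tau(1,z) = \tau(1,u_j)\,r^k\,\tau(u_j,1) \quad \text{and} \quad \tau(1,z') = \tau(1,u')\,r^k\,\tau(u',1).
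\end{equation}
Let $\mathcal{B}$ be the set of reduced traces of length at most $m$ whose letters are all independent of all letters of $r$. We claim that a conjugator exists if and only if there are $\gamma \in \Gamma$, $0 \leq j < k$, and $b \in \mathcal{B}$ with
\begin{equation}\label{eq:match}
\tau(u_j,\gamma^{-1}u') = b,
\end{equation}
and that any such $\gamma$ is a conjugator.

Suppose that $\gamma z\gamma^{-1} = z'$. Since $r$ is not a proper power, $\gamma^{-1}u'$ agrees with some $u_j$ on $E(z)$. Multiplying $\gamma$ on the right by a power of $z$, we may assume $0 \leq j < k$. Both vertices contain all inward roots of $z$, so $N(u_j,\gamma^{-1}u')$ consists of fixed roots. There are at most $m$ of these in any vertex, and they cross all forward roots. So~\eqref{eq:match} holds for some $b \in \mathcal{B}$. Conversely, \eqref{eq:match} gives $\tau(1,\gamma^{-1}) = \tau(1,u_j)\,b\,\tau(u',1)$. As $b$ commutes with $r$, it follows from~\eqref{eq:powers} that $\tau(1,\gamma^{-1}z'\gamma) = \tau(1,z)$. This proves the claim.

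It remains to test~\eqref{eq:match}. Let $c_j$ be a foot of $u_j$, and $c'$ a foot of $u'$. Putting $w = \gamma^{-1}c'$, we see that~\eqref{eq:match} has a solution $\gamma \in \Gamma$ exactly when there is a chamber $w \in \Gamma c'$ with
\[
\tau(c_j,w) = \tau(c_j,u_j)\,b\,\tau(u',c').
\]
By Lemma~\ref{lem:period}, applied to both $z$ and $z'$, the right-hand side has length at most $C|r|$. By Lemma~\ref{lem:walk}, the walk decides this condition in time $O(|r|)$, using only the images of $c_j$ and $c'$ in $W/\Gamma$.

We find $c_0$ and $c'$ by walks from $1$, in time $O(n)$. We find $c_{j+1}$ and $\tau(c_{j+1},u_{j+1})$ by the walk from $(c_j,\tau(c_j,u_j)r)$, in time $O(|r|)$. As $|\mathcal{B}| \leq C$, all the tests together take time $O(k|r|) = O(n)$. If a test succeeds, the outputs of the walks give a word of length $O(n)$ for $\gamma = c'w^{-1}$.
\end{proof}

\begin{prop}\label{prop:essentialAlg}
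Theorem~\ref{thm:time} holds when $W$ is indefinite and the inputs are essential.
\end{prop}

\begin{proof}
Put $z = x^m$. For each $y_0$ in a fixed transversal of $\Gamma$, apply Lemma~\ref{lem:Gamma} to the essential elements $z$ and $y_0^{-1}(x')^my_0$. If it returns $\gamma$, test whether $y_0\gamma$ conjugates $x$ to $x'$.

We check that no conjugator is missed. If $y \in y_0\Gamma$ conjugates $x$ to $x'$, then the lemma does return some $\gamma$, and $(y_0\gamma)^{-1}y$ lies in the centralizer of $z$ in $\Gamma$. This centralizer is infinite cyclic by Proposition~\ref{prop:essential}(4). Conjugation by $x$ preserves it and fixes $z \neq 1$, so $x$ centralizes it. Hence $y_0\gamma$ also conjugates $x$ to $x'$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:time}}\label{sec:proofTime}

Let $W$ be arbitrary, and put $z = x^m \in \Gamma$. Starting at $c = 1$, we store $\tau(c,zc)$ and replace $c$ by $cs$ whenever this shortens the stored trace. Since
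\[
\tau(cs,zcs) = [c\alpha_s]^{-1}\,\tau(c,zc)\,[c\alpha_s],
\]
each step takes constant time, and there are at most $\ell(z)$ steps. We then replace $x$ by $c^{-1}xc$. By Proposition~\ref{prop:standard}, we now have $\Pc(x^m) = W_J$ with all components infinite. The set $J$ consists of the letters in a reduced word for $x^m$. We do the same for $x'$, and obtain $J'$.

If $J \neq J'$, then $x$ and $x'$ are not conjugate, by Theorem~\ref{thm:Deodhar}. If $J = J'$, the same theorem shows that $x$, $x'$, and every conjugator lie in the product~\eqref{eq:product}. We compute reduced words for $x$ and $x'$, and sort their letters into the factors. In $W_{J^\perp}$, both elements have finite order, and we apply Proposition~\ref{prop:torsion}. In each $W_{J_i}$, both are essential, and we apply Proposition~\ref{prop:affine} or Proposition~\ref{prop:essentialAlg} to that Coxeter system.

The elements $x$ and $x'$ are conjugate if and only if they are conjugate in every factor. In that case we multiply the conjugators found in the factors, and undo the two initial conjugations. We have used a bounded number of linear-time procedures, each on an input of length $O(n)$. This completes the proof of Theorem~\ref{thm:time}. \qed

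\renewcommand{\refname}{Bibliography}
\begin{thebibliography}{MST24b}

\bibitem[AB23]{AbbottBehrstock}
C.~Abbott and J.~Behrstock.
Conjugator lengths in hierarchically hyperbolic groups.
\emph{Groups Geom. Dyn.}, 17, 2023.

\bibitem[BH93]{BrinkHowlett}
B.~Brink and R.~B. Howlett.
A finiteness property and an automatic structure for Coxeter groups.
\emph{Math. Ann.}, 296:179--190, 1993.

\bibitem[BH99]{BridsonHaefliger}
M.~R. Bridson and A.~Haefliger.
\emph{Metric spaces of non-positive curvature}.
Springer, 1999.

\bibitem[BRS26]{BridsonRileySale}
M.~R. Bridson, T.~R. Riley, and A.~W. Sale.
Conjugator length in finitely presented groups, 2026.
arXiv:2607.20401.

\bibitem[Cap06]{Caprace}
P.-E. Caprace.
Conjugacy of $2$-spherical subgroups of Coxeter groups and parallel walls.
\emph{Algebr. Geom. Topol.}, 6:1987--2029, 2006.

\bibitem[CCT26]{CashenChuTao}
C.~H. Cashen, M.~Chu, and J.~Tao.
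Hierarchical hyperbolicity of Coxeter groups, 2026.
arXiv:2611.17426.

\bibitem[CF10]{CapraceFujiwara}
P.-E. Caprace and K.~Fujiwara.
Rank-one isometries of buildings and quasi-morphisms of Kac--Moody groups.
\emph{Geom. Funct. Anal.}, 19:1296--1319, 2010.

\bibitem[CGW09]{CGW}
J.~Crisp, E.~Godelle, and B.~Wiest.
The conjugacy problem in subgroups of right-angled Artin groups.
\emph{J. Topol.}, 2:442--460, 2009.

\bibitem[Deo82]{Deodhar}
V.~V. Deodhar.
On the root system of a Coxeter group.
\emph{Comm. Algebra}, 10:611--630, 1982.

\bibitem[DR95]{Traces}
V.~Diekert and G.~Rozenberg, editors.
\emph{The book of traces}.
World Scientific, 1995.

\bibitem[Dye19]{Dyer}
M.~J. Dyer.
Imaginary cone and reflection subgroups of Coxeter groups.
\emph{Dissertationes Math.}, 545, 2019.

\bibitem[EH06]{EpsteinHolt}
D.~Epstein and D.~Holt.
The linearity of the conjugacy problem in word-hyperbolic groups.
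\emph{Internat. J. Algebra Comput.}, 16:287--305, 2006.

\bibitem[Fu13]{Fu}
X.~Fu.
Coxeter groups, imaginary cones and dominance.
\emph{Pacific J. Math.}, 262:339--363, 2013.

\bibitem[GM26]{GarciaMejiaMigliorini}
J.~Garc\'ia-Mej\'ia and M.~Migliorini.
Conjugator length of Bestvina--Brady groups, 2026.
arXiv:2611.05619.

\bibitem[Hum90]{Humphreys}
J.~E. Humphreys.
\emph{Reflection groups and Coxeter groups}.
Cambridge University Press, 1990.

\bibitem[HW10]{HaglundWise}
F.~Haglund and D.~T. Wise.
Coxeter groups are virtually special.
\emph{Adv. Math.}, 224:1890--1903, 2010.

\bibitem[KMP77]{KMP}
D.~E. Knuth, J.~H. Morris, and V.~R. Pratt.
Fast pattern matching in strings.
\emph{SIAM J. Comput.}, 6:323--350, 1977.

\bibitem[Kra09]{Krammer}
D.~Krammer.
The conjugacy problem for Coxeter groups.
\emph{Groups Geom. Dyn.}, 3:71--171, 2009.

\bibitem[Lys89]{Lysenok}
I.~G. Lys\"enok.
Some algorithmic properties of hyperbolic groups.
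\emph{Izv. Akad. Nauk SSSR Ser. Mat.}, 53:814--832, 1989.

\bibitem[Mar21]{Marquis}
T.~Marquis.
Cyclically reduced elements in Coxeter groups.
\emph{Ann. Sci. \'Ec. Norm. Sup\'er. (4)}, 54:483--502, 2021.

\bibitem[Mou88]{Moussong}
G.~Moussong.
\emph{Hyperbolic Coxeter groups}.
PhD thesis, The Ohio State University, 1988.

\bibitem[MST24a]{MSTaffine}
E.~Mili\'cevi\'c, P.~Schwer, and A.~Thomas.
The geometry of conjugation in affine Coxeter groups, 2024.
arXiv:2407.08080.

\bibitem[MST24b]{MSTeuclid}
E.~Mili\'cevi\'c, P.~Schwer, and A.~Thomas.
The geometry of conjugation in Euclidean isometry groups, 2024.
arXiv:2407.08078.

\bibitem[NR03]{NibloReeves}
G.~A. Niblo and L.~D. Reeves.
Coxeter groups act on CAT(0) cube complexes.
\emph{J. Group Theory}, 6:399--413, 2003.

\bibitem[Ser89]{Servatius}
H.~Servatius.
Automorphisms of graph groups.
\emph{J. Algebra}, 126:34--60, 1989.

\bibitem[SRS25]{SantosRegoSchwer}
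Y.~Santos~Rego and P.~Schwer.
Conjugator length of locally compact groups of Euclidean isometries.
Preprint, 2025.

\bibitem[Wra88]{Wrathall}
C.~Wrathall.
The word problem for free partially commutative groups.
\emph{J. Symbolic Comput.}, 6:99--104, 1988.

\end{thebibliography}

\end{document}
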